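\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\rs}{\widehat{\C}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\QQQ}{\mathcal{Q}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\nopagebreak\hfill\rule{2mm}{2.5mm}\par\medskip}
\newcommand{\gap}{\vspace{5pt}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
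\newtheorem{cor}[thm]{Corollary}

\title{Thurston's pullback contracts almost every curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every postcritically finite rational map with nonempty Fatou set shortens typical simple closed curves at a doubly exponential rate: outside a set of vanishing proportion, curves of length at most $L$ pull back in $O(\log\log L)$ steps to curves of length at most a power of $\log L$. The reason is that the pullback map on Teichm\"uller space contracts all holomorphic disks in the mean. For any Thurston map with a periodic critical point, the same mechanism shows that all but an exponentially small proportion of the twisted iterates are equivalent to rational maps. We also determine when Pilgrim's virtual endomorphism of the mapping class group is contracting, and compute its contraction coefficient when it is not.
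\end{abstract}

\tableofcontents

\section{Introduction}

A Thurston map acts by pullback on curves, on a finite-index subgroup of the mapping class group, and on Teichm\"uller space. Pilgrim \cite{Pil} tied the first two actions together and used contraction of the second to control the first. That contraction fails already for $z^2+i$. In this work we identify exactly when it fails. We also show that, as soon as one critical point is periodic, contraction always holds in the mean.

We first fix terminology, following \cite{DH,Pil}.
\gap

\noindent{\bf Thurston maps.} Let $f:S^2\to S^2$ be an orientation-preserving branched covering of degree $d\ge2$ whose postcritical set $P$ is finite. We assume throughout that $\#P=m+3\geq 4$ and that the orbifold of $f$ is hyperbolic. The second condition is automatic if $f$ has a periodic critical point. For rational $f$, having such a point is the same as having nonempty Fatou set. We write $\sigma=\sigma_f$ for the pullback map on the Teichm\"uller space $\TTT$ of $(S^2,P)$. It has a fixed point if and only if $f$ is equivalent to a rational map, and then its iterates converge to that point, locally uniformly \cite{DH}.
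\gap

\noindent{\bf Curves.} Let $\CCC$ be the set of homotopy classes of essential, nonperipheral simple closed curves in $S^2-P$. The Thurston linear transformation is given by
\[ \LLL_f(\gamma)=\sum_{\tilde\gamma}\frac{[\tilde\gamma]}{\deg(f:\tilde\gamma\to\gamma)},\]
the sum being over those components of $f^{-1}(\gamma)$ which represent elements of $\CCC$.

Suppose $f$ is rational. Let $\ell(\gamma)$ be the length of the geodesic representing $\gamma$ in the hyperbolic surface $\rs-P$, and put $\CCC_L=\{\gamma:\ell(\gamma)\le L\}$. Let $\ell_n(\gamma)$ be the largest length of an element of $\CCC$ represented by a component of $f^{-n}(\gamma)$, or $0$ if there is none.

Pilgrim conjectured that the iterated preimages of every curve eventually lie in one finite subset of $\CCC$; see the survey \cite{Pil2}. This has been proved for polynomials \cite{BLMW}, with an exponential rate in \cite{WZ}, for critically fixed maps \cite{Hl}, and for certain gluings of polynomials \cite{Wu}. When $\#P=4$ it is a theorem of Bartholdi, Dudko and Pilgrim \cite{BDP}; see also \cite{KL,BHL}. Kahn and Park \cite{KP} study the general case by means of measured foliations. Each of the positive results just listed requires either $\#P=4$ or a special combinatorial structure.
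\gap

\noindent{\bf Virtual endomorphism.} Let $G$ be the pure mapping class group of $(S^2,P)$, with a word length $|\cdot|$. Lifting homeomorphisms defines a homomorphism $\phi_f$ from a finite-index subgroup $\dom(\phi_f)$ to $G$, with $g\circ f\simeq f\circ\phi_f(g)$ \cite[\S5]{Pil}. It is \emph{contracting} if
\[ \rho(\phi_f)=\limsup_{n\to\infty}\Big(\limsup_{g\in\dom(\phi_f^n),\ |g|\to\infty}\frac{|\phi_f^n(g)|}{|g|}\Big)^{1/n}\]
is less than $1$.
\gap

\noindent{\bf Results.} Our main theorem applies to every hyperbolic postcritically finite rational map, among others, whatever the size of $P$.

\begin{thm}\label{thm:curves}
Suppose $f$ is rational and has a periodic critical point. Then there are $C>0$ and $\theta<1$ such that for all $n\ge0$ and $L\ge C$,
\[ \frac1{\#\CCC_L}\sum_{\gamma\in\CCC_L}\log^+\frac{\ell_n(\gamma)}{C\,d^{\,n/2}}\ \le\ C\,\theta^n\log L .\]
\end{thm}

Thus it is the \emph{logarithm} of the length that typically decays exponentially.

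\begin{cor}\label{cor:curves}
For such $f$ there are $C,\kappa>0$ with the following property. For every $X\ge C$ there is $n\le 2\log_d X$ such that for all $L\ge C$,
\[ \frac{\#\{\gamma\in\CCC_L:\ell_n(\gamma)>X\}}{\#\CCC_L}\le C X^{-\kappa}\log L .\]
\end{cor}

Take $X=(\log L)^A$ with $A>1/\kappa$. Then almost every curve of length at most $L$ is reduced to length $(\log L)^A$ in $O(\log\log L)$ steps. Take instead $X=L^\varepsilon$. Then the proportion of exceptions is a negative power of $L$.

Theorem \ref{thm:curves} is deduced from a statement about the global dynamics of $\sigma$, in which no genericity is assumed. Let $o\in\TTT$ be the fixed point, let $\delta=\dist(o,\cdot)$ be the Teichm\"uller distance to it, and put $\Psi=\min(\delta,\delta^2)$.

\begin{thm}\label{thm:disks}
Let $f$ be as in Theorem \ref{thm:curves} and let $R>0$. There are $C>0$ and $\theta<1$ such that for every holomorphic map $u:\D\to\TTT$ with $\delta(u(0))\le R$, and all $n,t\ge0$,
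\[ \frac1{2\pi}\int_0^{2\pi}\Psi\big(\sigma^n(u(e^{i\vartheta}\tanh t))\big)\,d\vartheta\ \le\ C\,\theta^n(1+t).\]
\end{thm}

\noindent{\bf Applications I: obstructions are rare.}
Now let $f$ be a Thurston map, possibly obstructed. Choose representatives $g_1,\dots,g_D$ for the left cosets of $\dom(\phi_f)$ and put $f_i=g_i\circ f$. For a word $v\in\{1,\dots,D\}^n$, put $f_v=f_{v_1}\circ\dots\circ f_{v_n}$. If $gg_i=g_jg'$ with $g'\in\dom(\phi_f)$, then $g\circ f_i\simeq f_j\circ\phi_f(g')$. Repeating this gives the wreath recursion
\begin{equation}\label{eq:wreath}
g\circ f_v\simeq f_{g(v)}\circ g|_v ,
\end{equation}
where $v\mapsto g(v)$ permutes the words of length $n$ and $g|_v\in G$.

\begin{thm}\label{thm:twists}
Suppose the Thurston map $f$ has a periodic critical point. There are $C>0$ and $\theta<1$ such that for all $n\ge 1$:
\begin{enumerate}
\item $D^{-n}\sum_v\big|\,g|_v\big|\le C\theta^n|g|+C$ for every $g\in G$;
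\item $f_v$ is equivalent to a rational map for all but at most $C\theta^nD^n$ of the $D^n$ words $v$ of length $n$.
\end{enumerate}
\end{thm}

The second assertion is a counterpart of the theorem that random mapping classes are pseudo-Anosov \cite{Mah}. It applies even when no $f_i$ is equivalent to a rational map. An example is the formal mating of $z^2-1$ with itself, since a quadratic rational map has at most one cycle of period two.
\gap

\noindent{\bf Applications II: the contraction coefficient.}
The metric estimates behind Theorem \ref{thm:twists} also describe the worst case. Let
\[ r(\LLL_f)=\lim_{n\to\infty}\ \sup_{\gamma\in\CCC}\|\LLL_f^n\gamma\|_1^{1/n}\]
be the spectral radius of $\LLL_f$ on $\ell^1(\CCC)$. No periodic critical point is needed here.

\begin{thm}\label{thm:rho}
The virtual endomorphism $\phi_f$ is contracting if and only if $r(\LLL_f)<1$. If it is not contracting, then $\rho(\phi_f)=r(\LLL_f)$.
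\end{thm}

By \cite[Theorem 1.3]{Pil}, rationality is decided by the restrictions of $\LLL_f$ to invariant multicurves. Contraction on all of $G$ is therefore decided by the same operator, now acting on all curves at once.
\gap

\noindent{\bf Remarks.}
\begin{enumerate}
\item Theorem \ref{thm:curves} is statistical. It does not decide the fate of an individual curve, and it does not prove Pilgrim's conjecture. We also do not know whether Theorems \ref{thm:curves}, \ref{thm:disks} and \ref{thm:twists} hold without a periodic critical point. Theorem \ref{thm:curves} fails for flexible Latt\`es maps, which fix every curve.

\item The criterion in Theorem \ref{thm:rho} says that $\sup_\gamma\|\LLL_f^n\gamma\|_1<1$ for some $n$. For each $n$ this is a finite check, because $\dom(\phi^n_f)$ has finitely many orbits on $\CCC$. For $z^2+i$ the formulas of \cite[\S9]{Pil} give $\|\LLL_f\|=1$. As $\phi_f$ is not contracting there, $\rho(\phi_f)=1$. Contraction was known for hyperbolic polynomials \cite{Nek}. The use of an invariant compact part of moduli space goes back to \cite[\S7]{Pil} and \cite[\S7]{KPS}.

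\item The periodic critical point is used through Lemma \ref{lem:koebe}. This is an analytic form of the comparison of cotangent line classes by which Ramadas \cite{Ram} bounded the dynamical degrees of Hurwitz correspondences, and Lemma \ref{lem:drift} is a version of her first inequality. Related estimates give the height bounds of \cite{BIJL}. What is new here is to apply the inequality to transcendental disks in $\TTT$ and to convert it into control of distances and of curves. Lemma \ref{lem:lattice} is a shadow lemma in the spirit of \cite{ABEM}. The weighted metric in \S6 is borrowed from the theory of Markov chains \cite{HM}.
\end{enumerate}

\noindent{\bf Organization.} In \S2 we collect facts about the geometry of $\TTT$, and in \S3 we prove three estimates for pullback maps. Theorem \ref{thm:disks} is proved in \S4, and Theorem \ref{thm:curves} and its corollary in \S5. The proofs of Theorems \ref{thm:twists} and \ref{thm:rho} occupy \S\S6 and 7.
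\gap

\noindent{\bf Conventions.} Maps and mapping classes are composed from right to left. The letter $C$ denotes a positive constant which may change from line to line. It depends on $f$ and on fixed choices; further dependence is shown by a subscript. We write $A\asymp B$ if $A\le CB$ and $B\le CA$, and $x_+=\max(x,0)$.

\section{Teichm\"uller space}

We use standard facts about $\TTT$ freely; see \cite{Hub}. The Teichm\"uller metric, with length element $ds$, equals the Kobayashi metric. It is normalized so that $\dist(0,\tanh t)=t$ on a Teichm\"uller disk. Closed balls $B(x,R)$ are compact. The group $G$ acts freely by $g[\psi]=[\psi\circ g^{-1}]$, and we put $\MMM=\TTT/G$.
\gap

\noindent{\bf Coordinates.} Fix $p\in P$ and put $P'=P-\{p\}$. Represent $\tau\in\TTT$ by a homeomorphism $S^2\to\rs$ which sends $p$ to $\infty$ and two chosen points of $P'$ to $0$ and $1$. Let $z_a(\tau)$ be the image of $a\in P'$. These functions identify $\MMM$ with the complement in $\C^m$ of the hyperplanes $z_a=z_b$.

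Let $\chi:\MMM\to\C-\{0,1\}$ run through the cross-ratios of ordered quadruples of distinct points of $P$. Let $\lambda(\zeta)|d\zeta|$ be the hyperbolic metric of $\C-\{0,1\}$, with area form $\omega_0$. Put
\[ h=\frac12\log\sum_{a\in P'}|z_a|^2,\qquad V=1+\sum_\chi\big|\log|\chi|\big|,\qquad \omega=\sum_\chi\chi^*\omega_0 .\]
We regard these as $G$-invariant objects on $\TTT$. The function $h$ is smooth, nonnegative and plurisubharmonic, and $V$ is proper on $\MMM$. Let $\sys(\tau)$ be the length of the shortest closed geodesic on the punctured sphere $\tau$.

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item The Hermitian metric $\omega$ is comparable to the Teichm\"uller metric, and $\ddb h\le C\omega$.
\item There are a smooth function $U$ and a constant $c_1$ such that $\omega=\ddb U$ and $U-c_1h$ is bounded above.
\item $V\asymp1/\sys$. In particular $V(\tau')\le Ce^{2\dist(\tau,\tau')}V(\tau)$.
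\item Every path from $\tau$ to $g\tau$ satisfies $|g|\le C\int V\,ds+C_\tau$.
\end{enumerate}
\end{lemma}

\pf We use the Deligne--Mumford compactification of $\MMM$ \cite[Appendix D]{MS}. Near each of its points, $m$ of the cross-ratios $t_1,\dots,t_m$ form holomorphic coordinates. The first $s$ of them vanish at the point, the others take values in $\C-\{0,1\}$, and the boundary is $\{t_1\cdots t_s=0\}$. A loop around $t_i=0$ represents the Dehn twist about the $i$th pinched curve.

\noindent{\bf 1.} By the Schwarz lemma, each $\chi^*(\lambda|d\zeta|)$ is at most a constant times the Kobayashi metric. Conversely, the Kobayashi metric of $\MMM$ is at most that of a punctured polydisk in one of the charts above. On a smaller polydisk the latter is bounded by a multiple of $\omega$, and finitely many smaller polydisks cover.

The form $\ddb h$ is a multiple of the Fubini--Study form. After dividing by the $z_a$ of largest modulus, the nonconstant affine coordinates are cross-ratios of modulus at most one. Since $\lambda$ is bounded below on $\overline\D-\{0,1\}$, the second assertion follows.

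\noindent{\bf 2.} We have $\omega_0=2\ddb\log\lambda$ and $\lambda(\zeta)|\zeta||\zeta-1|\le C(1+|\zeta|)$. Write $\chi=A/B$, where $A$ and $B$ are products of at most two differences $z_a-z_b$. The function
\[U_\chi=\log\big(\lambda(\chi)\,|\chi|\,|\chi-1|\,|B|\big)\]
differs from $\log\lambda(\chi)$ by a pluriharmonic function. Also $U_\chi\le\log(|A|+|B|)+C\le 2h+C$. Take $U=2\sum_\chi U_\chi$.

\noindent{\bf 3.} A short geodesic of length $l$ has a collar of modulus $\asymp1/l$ separating two pairs of marked points. So $1/l\le CV$. Conversely, if $|\log|\chi||$ is large, then a round annulus of comparable modulus separates two pairs. It contains a round subannulus which misses the marked points and has at least $1/m$ times its modulus. This gives a geodesic of length at most $C/|\log|\chi||$. The last assertion is Wolpert's inequality for hyperbolic lengths.

\noindent{\bf 4.} Replace $t_i$ by $(|t_i|,\arg t_i)$ for $i\le s$. This real blow-up is a compact manifold with corners whose interior is $\MMM$. A Riemannian metric on it is locally bounded by a multiple of
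\[\sum_{i\le s}|dt_i|^2/|t_i|^2+\sum_{i>s}|dt_i|^2,\]
and hence by $CV^2\omega$. Now apply the \v{S}varc--Milnor lemma to its universal cover. \qed

\begin{lemma}\label{lem:smooth}
Let $o\in\TTT$ and $\delta=\dist(o,\cdot)$. There is a smooth function $\Phi\ge0$ on $\TTT$ with
\[ \Phi(o)=0,\qquad|\Phi-\delta|\le C,\qquad\ddb\Phi\le C\omega .\]
Moreover, every ball of radius $R\geq 1$ can be covered by $e^{CR}$ balls of radius $1$.
\end{lemma}

\pf Let $x\in\TTT$. The Bers embedding based at $x$, followed by a linear map, is a biholomorphism $b_x$ from $\TTT$ onto a domain in $\C^m$ with $b_x(x)=0$. The domain contains the unit ball and lies in a ball whose radius depends only on $m$. By the Schwarz lemma there is $r\in(0,1)$ such that the charts $b_x$ are uniformly bi-Lipschitz on $B(x,4r)$.

It follows that every ball of radius $2r$ is covered by boundedly many balls of radius $r$. As $\TTT$ is a geodesic space, this gives the last assertion.

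Let $\{x_i\}$ be a maximal $r$-separated set. The balls $B(x_i,2r)$ have bounded overlap. Bump functions in the charts $b_{x_i}$ give a subordinate partition of unity $\{\varphi_i\}$, with $\ddb\varphi_i$ uniformly bounded in the Teichm\"uller metric. Put $\Phi=\sum_i(\delta(x_i)-2r)_+\,\varphi_i$. The coefficients that occur near any given point differ by a bounded amount, so $\ddb\Phi$ is bounded. The other properties are clear. \qed

\section{Pullback maps}

A \emph{twisted iterate} of order $n$ is a composition of $n$ maps of the form $g\circ f$ with $g\in G$. It has the same postcritical set as $f^n$, the same action and local degrees on $P$, and the same local degrees over each point of $P$. In particular its orbifold is hyperbolic.

Let $F$ be a twisted iterate. For $\tau\in\TTT$ there is a rational map $F_\tau$ which represents $F$ in the normalized coordinates of $\sigma_F(\tau)$ and $\tau$. It depends holomorphically on $\tau$ \cite[\S2]{DH}. If $F$ fixes $p$ with local degree $K$, then near $\infty$
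\[ F_\tau(w)=c_F(\tau)\,w^K+O(|w|^{K-1}),\]
where $c_F$ is holomorphic on $\TTT$ and never zero.

\begin{lemma}\label{lem:koebe}
In this situation, for all $a,b\in P'$,
\[ |c_F(\tau)|\cdot|z_a(\sigma_F\tau)-z_b(\sigma_F\tau)|^K\le 4^Ke^{h(\tau)} .\]
Consequently, with $C_0$ depending only on $m$,
\begin{equation}\label{eq:koebe}
h\circ\sigma_F\le\frac1K\big(h-\log|c_F|\big)+C_0 .
\end{equation}
\end{lemma}

\pf Put $s=e^{h(\tau)}$. The disk $\{|z|>s\}\cup\{\infty\}$ contains no marked point other than $\infty$, and hence no other critical value of $F_\tau$. Let $\Omega$ be the component of its preimage containing $\infty$. Then there is a conformal isomorphism
\[\psi:\{|\zeta|>s^{1/K}\}\cup\{\infty\}\to\Omega\quad\text{with}\quad F_\tau(\psi(\zeta))=\zeta^K,\]
and $|\psi(\zeta)/\zeta|\to|c_F(\tau)|^{-1/K}$ at infinity.

The complement of $\Omega$ is thus a continuum of capacity $(s/|c_F(\tau)|)^{1/K}$. By Koebe's theorem its diameter is at most four times this number. It contains every $z_a(\sigma_F\tau)$, because $\infty$ is the only point of $\Omega$ mapped to a marked point. This proves the first inequality. The second follows because one of the $z_a$ is zero. \qed

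The next two lemmas come from the proof of Thurston's theorem. We need them in the following form.

\begin{lemma}\label{lem:strict}
If $F$ is a twisted iterate of order at least $N_0=2^{\#P}$, then $\|D\sigma_F\|<1$ at every point of $\TTT$.
\end{lemma}

\pf We follow \cite[Proposition 3.3]{DH}. Write $F=F_1\circ\dots\circ F_n$. The coderivative of $\sigma_F$ is the pushforward of integrable quadratic differentials with poles in $P$. Suppose it preserves the norm of some $q_n\ne0$, and put $q_{j-1}=(F_j)_*q_j$. Each step then preserves the norm, which forces $q_j=F_j^*q_{j-1}/d$.

Let $Z_0$ be the set of poles of $q_0$, so $\#Z_0\ge4$. Let $Z_j$ be the set of noncritical $F_j$-preimages of points of $Z_{j-1}$. It consists of poles of $q_j$, so $Z_j\subset P$. By the Riemann--Hurwitz formula,
\[ \#Z_j-4\ge d\,(\#Z_{j-1}-4).\]
Equality holds only if all critical points of $F_j$ are simple and map into $Z_{j-1}$.

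Since $n\ge N_0$, we have $Z_i=Z_j$ for some $i<j$. All the sets in between then have four points, and equality holds at each of those steps. So $F_{i+1}\circ\dots\circ F_j$ is a self-covering of an orbifold of signature $(2,2,2,2)$. This contradicts the hyperbolicity of its orbifold. \qed

\begin{lemma}\label{lem:depth}
We have $V\circ\sigma^n\le C\,\|\LLL_f^n\|\,V+C_n$, where $\|\cdot\|$ is the operator norm on $\ell^1(\CCC)$. In particular $V\circ\sigma\le CV$.
\end{lemma}

\pf Let $X$ be the punctured sphere $\sigma^n(\tau)$, and let $\beta$ be its shortest geodesic. Let $X'\subset X$ be obtained by removing the remaining points of $f^{-n}(P)$, say $e$ in number. By \cite[Theorem 7.1]{DH},
\[ \frac1{\ell_X(\beta)}\le\sum_{\beta'}\frac1{\ell_{X'}(\beta')}+\frac2\pi+e+1,\]
where $\beta'$ runs over the simple closed geodesics of $X'$ which have length less than $1$ and are homotopic to $\beta$ in $X$.

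The surface $X'$ covers the punctured sphere $\tau$. Each $\beta'$ covers a geodesic $\gamma$ of length less than $1$, and $\ell_{X'}(\beta')=\deg(\beta'\to\gamma)\,\ell_\tau(\gamma)$. By the collar lemma such geodesics $\gamma$ are simple and disjoint, so there are at most $m$ of them. The sum is therefore at most $m\|\LLL_f^n\|/\sys(\tau)$. Now use Lemma \ref{lem:geom}(3). \qed

\section{Holomorphic disks}

In this section we prove Theorem \ref{thm:disks}. Since $\Psi\circ\sigma\le\Psi$, we may replace $f$ by an iterate. So we assume that $f$ fixes $p$ with local degree $k\ge2$.

Fix $R$. Call $u$ \emph{admissible} if it is a holomorphic map from a neighborhood of $\overline\D$ to $\TTT$ with $\delta(u(0))\le R$. If $u$ is admissible, so is $\sigma\circ u$. For a continuous function $F$ on $\TTT$, put
\[ \mean F_u=\frac1{2\pi}\int_0^{2\pi}F(u(e^{i\vartheta}))\,d\vartheta,\qquad\Delta_uF=\mean F_u-F(u(0)).\]
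Then $\Delta_uF\ge0$ if $F$ is plurisubharmonic, and $\Delta_uF=0$ if $F$ is pluriharmonic. The number $\Delta_uh\geq 0$ is the Nevanlinna characteristic of $u$, viewed as a map to projective space.

The plan is as follows. Averaging (\ref{eq:koebe}) removes the term $\log|c_F|$, so $\sigma$ divides the characteristic by $k$, up to an additive constant. We show that the characteristic controls distances in $\TTT$, and then use this to remove the constant.

Let $b=b_o$ be the Bers embedding used in Lemma \ref{lem:smooth}. It is a bounded open embedding with $b(o)=0$, so $|b|\asymp\min(\delta,1)$. Define
\[ \beta(u)=\delta(u(0))+\mean{|b|^2}_u,\qquad a(u)=\Delta_uh+\beta(u).\]

\begin{lemma}\label{lem:taylor}
The following hold for all admissible $u$.
\begin{enumerate}
\item If $F$ is smooth and bounded above, then $\Delta_uF\le C_F\,\beta(u)$.
\item Suppose the smooth functions $F_N$ are uniformly bounded above and converge to a constant, together with their derivatives, uniformly on compact sets. Then
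\[\Delta_uF_N\le\varepsilon_N\big(\delta(u(0))+\mean\Psi_u\big),\]
where $\varepsilon_N\to0$ does not depend on $u$.
\end{enumerate}
\end{lemma}

\pf Subtract from $F$ the real affine function of $b$ which has the same value and differential at $o$. This function is bounded and pluriharmonic. So the remainder $\tilde F$ is bounded above, and $\Delta_u\tilde F=\Delta_uF$.

\noindent{\bf 1.} Near $o$ we have $\tilde F\le C_F|b|^2$ by Taylor's formula. Away from $o$ the same holds because $|b|$ is bounded below. On $B(o,R)$ we have $|\tilde F|\le C_F\delta$. The assertion follows.

\noindent{\bf 2.} The remainders $\tilde F_N$ have a common upper bound $C$, and they tend to zero with their derivatives on compact sets. Fix $M\geq 1$. Outside $B(o,M)$ we have $\tilde F_N\le(C/M)\Psi$. On $B(o,M)$, Taylor's formula gives $|\tilde F_N|\le\Psi/M$ for large $N$. As $M$ is arbitrary and $\Psi\leq\delta$, the assertion follows. \qed

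\begin{lemma}\label{lem:distance}
For admissible $u$ we have $\mean\Psi_u\le C\,a(u)$.
\end{lemma}

\pf Take $\Phi$ from Lemma \ref{lem:smooth}, and $U$, $c_1$ from Lemma \ref{lem:geom}(2). For large $C$ the function $CU-\Phi$ is plurisubharmonic. Hence, by Lemma \ref{lem:taylor}(1),
\[ \Delta_u\Phi\le C\Delta_uU=Cc_1\Delta_uh+C\Delta_u(U-c_1h)\le C\,a(u).\]
Since $\Phi(o)=0$, we have $\Phi(u(0))\le C\delta(u(0))$, and so $\mean\Phi_u\le Ca(u)$. Finally $\Psi\le C(\Phi+|b|^2)$, because $\Phi\ge(\delta-C)_+$. \qed

\begin{lemma}\label{lem:half}
There is $N$ such that $a(\sigma^N\circ u)\le\frac12a(u)$ for all admissible $u$.
\end{lemma}

\pf Write $c=c_f$ and $c_N=c_{f^N}$, and put
\[ F_N=h\circ\sigma^N+k^{-N}\big(\log|c_N|-h\big).\]
By (\ref{eq:koebe}), $F_N\le C_0$ for every $N$.

Since $(f^N)_\tau=f_\tau\circ f_{\sigma\tau}\circ\dots\circ f_{\sigma^{N-1}\tau}$, we have
\[ k^{-N}\log|c_N|=\sum_{j=0}^{N-1}k^{j-N}\log|c\circ\sigma^j| .\]
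The maps $\sigma^j$ converge to $o$ locally uniformly. So these pluriharmonic functions converge locally uniformly to the constant $(k-1)^{-1}\log|c(o)|$. Also $h\circ\sigma^N\to h(o)$ and $k^{-N}h\to0$. By Cauchy's estimates, the derivatives of all three terms tend to zero on compact sets.

Lemma \ref{lem:taylor}(2) therefore applies to $F_N$. As $\Delta_u\log|c_N|=0$, it gives
\[ \Delta_{\sigma^N\circ u}h=k^{-N}\Delta_uh+\Delta_uF_N\le k^{-N}\Delta_uh+\varepsilon_N\big(\delta(u(0))+\mean\Psi_u\big).\]

Enlarge $\varepsilon_N$, keeping $\varepsilon_N\to0$. By Cauchy's estimates again, we may assume that $\delta\circ\sigma^N\le\varepsilon_N\delta$ on $B(o,R)$. Applying Lemma \ref{lem:taylor}(2) to $|b\circ\sigma^N|^2$, and using $|b|\le C\delta$ and $|b|\leq C$ at the center of the disk, we may also assume that
\[ \beta(\sigma^N\circ u)\le\varepsilon_N\big(\delta(u(0))+\mean\Psi_u\big).\]
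By Lemma \ref{lem:distance} we conclude that $a(\sigma^N\circ u)\le(k^{-N}+C\varepsilon_N)\,a(u)$. \qed

\noindent{\bf Proof of Theorem \ref{thm:disks}.} Put $u_t(\zeta)=u(\zeta\tanh t)$. This is an admissible disk, and $\beta(u_t)\le C$. By Lemma \ref{lem:geom}(1) and the Schwarz lemma,
\[\ddb(h\circ u)\le C\,\ddb\log\frac1{1-|\zeta|^2}.\]
Therefore $\Delta_{u_t}h\le C\log\cosh^2t\le Ct$, and $a(u_t)\le C(1+t)$. For $jN\le n<(j+1)N$, Lemmas \ref{lem:distance} and \ref{lem:half} give
\[ \mean{\Psi\circ\sigma^n}_{u_t}\le\mean\Psi_{\sigma^{jN}\circ u_t}\le C\,2^{-j}(1+t).\]
\qed

\section{From disks to curves}

We now prove Theorem \ref{thm:curves}. We first pass from Teichm\"uller disks to the orbit $Go$, and then from this orbit to curves.
\gap

\noindent{\bf Quadratic differentials.} We recall some standard facts; see \cite{GM,Mas} and \cite[\S2]{ABEM}. Let $\MF$ be the space of measured foliations and $\Ext_\tau$ the extremal length. The Thurston measure $\nu$ on $\MF$ is $G$-invariant and homogeneous of degree $2m$. We normalize it so that $B=\{\xi:\Ext_o(\xi)\le1\}$ has measure $1$.

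Let $\pi:\QQQ\to\TTT$ be the bundle of nonzero integrable holomorphic quadratic differentials. Taking the horizontal and vertical foliations identifies $\QQQ$ with the open set of jointly filling pairs $(\xi,\eta)\in\MF\times\MF$. Under this identification:
\begin{itemize}
\item the area of $(\xi,\eta)$ is the intersection number $i(\xi,\eta)$;
\item multiplying both entries by the same positive number does not change the base point;
\item the Teichm\"uller flow is $A_t(\xi,\eta)=(e^t\xi,e^{-t}\eta)$;
\item $\mu=\nu\times\nu$ is the Masur--Veech measure, and it is invariant under the rotations $q\mapsto e^{i\vartheta}q$.
\end{itemize}
Almost every $\eta$ is minimal, filling and uniquely ergodic. So for each $\xi\ne0$, the pair $(\xi,\eta)$ lies in $\QQQ$ for almost every $\eta$.

\begin{lemma}\label{lem:lattice}
There are $C$ and $\theta<1$ such that for all $n,t\ge0$,
\[ \sum_{g\in G:\ \delta(go)\le t}\big(\delta(\sigma^n(go))-C\big)_+\le C\,\theta^n(1+t)\,e^{2mt}.\]
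\end{lemma}

\pf Suppose $\Ext_o(\xi)=1$. There is a compact subset of $B$, of measure at least $0.9$, all of whose elements form filling pairs with $\xi$. Since $\QQQ$ is open, the same set works for a compact neighborhood of $\xi$. The set $\{\Ext_o=1\}$ is compact. So there is a compact $\KKK\subset\QQQ$, symmetric in the two entries, such that
\[ \nu\{\eta\in B:(\xi,\eta)\in\KKK\}\ge0.9\quad\text{whenever }\Ext_o(\xi)=1 .\]

Let $j\geq 0$ be an integer, and suppose $j-1<\delta(go)\le j$. For $(\xi,\eta)\in gB\times B$, put $x=\Ext_o(\xi)^{1/2}$ and $y=\Ext_{go}(\eta)^{1/2}$. The set $gB\times B$ has measure $1$, and $\nu\{x<0.1\}\le0.01$. By Fubini's theorem, a subset of measure at least $1/2$ satisfies
\[ (\xi/x,\eta)\in\KKK,\qquad(\xi,\eta/y)\in g\KKK,\qquad x\ge0.1 .\]

Consider such a pair. Areas are bounded above and below on $\KKK$, so $x\asymp i(\xi,\eta)\asymp y$. The base points of $(\xi/x,\eta)$ and $(\xi,\eta/y)$ are within bounded distance of $o$ and $go$, respectively. They lie on one Teichm\"uller geodesic, at distance $\frac12|\log xy|$ from each other. Since $x\ge0.1$, it follows that $x\asymp y\asymp e^j$.

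Let $E_g$ be the set of differentials $(e^{-j}\xi,\eta)$ obtained from these pairs. Then $\mu(E_g)\ge\frac12e^{-2mj}$. All the sets $E_g$ lie in one compact, rotation-invariant set $\KKK'\subset\QQQ$. For $q\in E_g$, the point $\pi(A_jq)=\pi(\xi,e^{-j}\eta)$ is within a bounded distance $C'$ of $go$.

As $G$ acts properly, for fixed $j$ each $q$ belongs to boundedly many of the sets $E_g$. Since $\sigma$ does not increase distances and $(\delta-1)_+\le\Psi$, we obtain
\[ e^{-2mj}\sum_{j-1<\delta(go)\le j}\big(\delta(\sigma^n(go))-C'-1\big)_+\le C\int_{\KKK'}\Psi\big(\sigma^n(\pi(A_jq))\big)\,d\mu(q).\]
By rotation invariance, the integrand may be replaced by its average over the differentials $e^{i\vartheta}q$. This is an average over the circle of radius $j$ in a Teichm\"uller disk centered in the compact set $\pi(\KKK')$. By Theorem \ref{thm:disks} it is at most $C\theta^n(1+j)$. Now sum over $j\le t+1$. \qed

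On the fixed surface $o$ we have $\ell\asymp\Ext_o^{1/2}$. We also use Kerckhoff's formula \cite{Ke}:
\[ e^{2\dist(\tau,\tau')}=\sup_{\alpha\in\CCC}\frac{\Ext_\tau(\alpha)}{\Ext_{\tau'}(\alpha)} .\]

\begin{lemma}\label{lem:marking}
There is a finite set $\CCC'\subset\CCC$ such that every $\gamma\in\CCC$ has the form $g\gamma'$, with $\gamma'\in\CCC'$ and $\delta(go)\le\log\ell(\gamma)+C$.
\end{lemma}

\pf Around each puncture choose a small horocycle disjoint from all simple closed geodesics. Join these horocycles by finitely many geodesic arcs to form a connected graph $\Sigma$. The geodesic $\gamma$ meets $\Sigma$.

Let $\Theta$ be a minimal connected subgraph of $\Sigma\cup\gamma$ containing $\gamma$ and the horocycles. Its length is at most $C\ell(\gamma)$. Collapsing each of these $m+4$ circles to a point turns $\Theta$ into a tree, all of whose leaves are among those points. So $\Theta$ has a bounded number of edges, once vertices of valence two are erased. Hence $(\Theta,\gamma)=g(\Theta',\gamma')$ for a homeomorphism $g$ representing an element of $G$ and a pair $(\Theta',\gamma')$ from a fixed finite list.

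The complementary components of $\Theta'$ are disks and once-punctured disks. So every $\alpha\in\CCC$ is homotopic to a path in $\Theta'$ with at most $C\ell(\alpha)$ edges. Applying $g$ gives $\ell(g\alpha)\le C\ell(\gamma)\ell(\alpha)$. Since $\Ext_{go}(g\alpha)=\Ext_o(\alpha)$, Kerckhoff's formula finishes the proof. \qed

\noindent{\bf Proof of Theorem \ref{thm:curves}.} Write each $\gamma\in\CCC_L$ as $g\gamma'$, using Lemma \ref{lem:marking}. Then $\Ext_{go}(\gamma)=\Ext_o(\gamma')\le C$.

Let $\tilde\gamma\in\CCC$ be represented by a component of $f^{-n}(\gamma)$. Lifting an annulus divides its modulus by at most $d^n$, so $\Ext_{\sigma^n(go)}(\tilde\gamma)\le Cd^n$. By Kerckhoff's formula,
\[ \ell_n(\gamma)\le C\,d^{\,n/2}\,e^{\delta(\sigma^n(go))}.\]

Each $g$ arises from at most $\#\CCC'$ curves $\gamma$. Lemma \ref{lem:lattice}, with $t=\log L+C$, therefore gives
\[ \sum_{\gamma\in\CCC_L}\log^+\frac{\ell_n(\gamma)}{Cd^{\,n/2}}\le C\,\theta^nL^{2m}\log L .\]
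Finally, $\#\CCC_L\asymp L^{2m}$ for large $L$ \cite{Mir}. \qed

\noindent{\bf Proof of Corollary \ref{cor:curves}.} Let $C\geq 1$ and $\theta$ be as in Theorem \ref{thm:curves}. Let $n$ be the largest integer with $eCd^{\,n/2}\le X$. Each curve with $\ell_n(\gamma)>X$ contributes at least $1$ to the sum in that theorem. Moreover $\theta^n\asymp X^{-\kappa}$, where $\kappa=2\log_d(1/\theta)$. \qed

\section{Twisted iterates}

In this section $f$ is any Thurston map with a periodic critical point $p$, and we prove Theorem \ref{thm:twists}. Write $\sigma_v=\sigma_{f_v}=\sigma_{v_n}\circ\dots\circ\sigma_{v_1}$, and let $\E_n$ denote the average over the words $v$ of length $n$. By (\ref{eq:wreath}),
\begin{equation}\label{eq:equiv}
\sigma_{g(v)}(g\tau)=g|_v\cdot\sigma_v(\tau),\qquad(f_{g(v)})_{g\tau}=(f_v)_\tau .
\end{equation}

\begin{lemma}\label{lem:drift}
There are $N\ge N_0$ and $C_1>0$ such that $\E_NV(\sigma_v\tau)\le\frac12V(\tau)+C_1$ for all $\tau$.
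\end{lemma}

\pf Let $N\geq N_0$ be a multiple of the period of $p$, and let $K$ be the local degree of $f^N$ at $p$. Write $c_v=c_{f_v}$. For distinct $a,b\in P'$, consider
\[ \Pi(\tau)=\prod_{v}c_v(\tau)\,\big(z_a(\sigma_v\tau)-z_b(\sigma_v\tau)\big)^K ,\]
the product being over all words of length $N$.

By (\ref{eq:equiv}), $\Pi$ is $G$-invariant. It is thus a holomorphic function on $\MMM\subset\C^m$ without zeros. By Lemma \ref{lem:koebe}, $|\Pi|\le C_Ne^{D^Nh}$. So $\Pi$ extends to a polynomial of degree at most $D^N$ whose zeros lie on the hyperplanes $z_{a'}=z_{b'}$. It is therefore a nonzero constant times a product of at most $D^N$ factors $z_{a'}-z_{b'}$.

Up to sign, each such factor is a product of at most two cross-ratios. Hence $\big|\log|z_{a'}-z_{b'}|\big|\le CV$, and likewise $h\le CV$. It follows that
\[ \E_N\Big(\frac1K\log|c_v|+\log|z_a-z_b|\circ\sigma_v\Big)=\frac{\log|\Pi|}{KD^N}\ge-\frac CKV-C_N .\]
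Combining this with (\ref{eq:koebe}) gives
\[ \E_N\big(h-\log|z_a-z_b|\big)\circ\sigma_v\le\frac CKV+C_N ,\]
where $C$ does not depend on $N$.

The functions $1+h-\log|z_a-z_b|$ are bounded below by a positive constant. Every cross-ratio is a quotient of products of equally many differences, so $V$ is at most a constant times the sum of these functions. Thus $\E_NV\circ\sigma_v\le(C/K)V+C_N$. Now choose $N$ so large that $C/K\le1/2$. \qed

For $\varepsilon>0$, let $\dist_*$ be the $G$-invariant distance with length element $(1+\varepsilon V)\,ds$.

\begin{lemma}\label{lem:average}
For small $\varepsilon$ there are $C$ and $\theta<1$ such that for all $x,y\in\TTT$ and all $n$,
\[ \E_n\dist_*(\sigma_vx,\sigma_vy)\le C\theta^n\dist_*(x,y).\]
\end{lemma}

\pf By (\ref{eq:equiv}), the maximum of $\|D\sigma_v\|$ over words of length $N$ is a continuous function on $\MMM$. By Lemma \ref{lem:strict} it is at most some $\theta_1<1$ on the compact set $\{V\le4C_1\}$. It is at most $1$ everywhere.

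Put $J=\E_N\big(\|D\sigma_v\|\,(1+\varepsilon V\circ\sigma_v)\big)$. Lemma \ref{lem:drift} gives
\[ J\le\theta_1(1+\varepsilon C_1)(1+\varepsilon V)\quad\text{where }V\le4C_1,\qquad J\le1+\tfrac34\varepsilon V\quad\text{where }V\ge4C_1 .\]
So for small $\varepsilon$ there is $\theta_2<1$ with $J\le\theta_2(1+\varepsilon V)$ everywhere. Integrating along paths proves the lemma for $n=N$, with constant $\theta_2$. Iterating proves it for multiples of $N$. The remaining steps cost a bounded factor, because each $\sigma_i$ is Lipschitz for $\dist_*$ by Lemma \ref{lem:depth}. \qed

\noindent{\bf Proof of Theorem \ref{thm:twists}.} Fix $x\in\TTT$. For a word $v$ of length $n$, let $x_j$ be the image of $x$ under the map associated with the last $j$ letters of $v$. Thus $x_0=x$ and $x_n=\sigma_vx$.

The points $x_j$ and $x_{j+1}$ are the images of $x$ and $\sigma_{v_{n-j}}x$ under the same map. So there is a constant $A\ge1$ with
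\begin{equation}\label{eq:tele}
\dist(x_j,x_{j+1})\le A,\qquad\E_n\dist_*(x_j,x_{j+1})\le C\theta^j .
\end{equation}
In particular $\E_n\dist_*(x,\sigma_vx)\le C$.

\noindent{\bf 1.} By (\ref{eq:equiv}) and the triangle inequality,
\[ \dist_*(x,g|_vx)\le\dist_*(x,\sigma_{g(v)}x)+\dist_*(\sigma_{g(v)}x,\sigma_{g(v)}(gx))+\dist_*(\sigma_vx,x).\]
We have $\dist_*(x,gx)\le C|g|$. Average over $v$, and apply Lemmas \ref{lem:average} and \ref{lem:geom}(4).

\noindent{\bf 2.} We may assume $n$ is large. Put $R=sn$, where $s\in(0,1)$ is a small constant, and put $j=\lfloor R/(4A)\rfloor$. By (\ref{eq:tele}) and Markov's inequality,
\[ \dist(x,\sigma_vx)\le R/4+1\]
outside a set of words of proportion at most $C\theta^j$.

By Lemma \ref{lem:smooth}, $B(x,R)$ is covered by $e^{CR}$ balls of radius $1$. By Lemma \ref{lem:geom}(3), their centers $y$ satisfy $\dist_*(x,y)\le e^{CR}$. By Lemma \ref{lem:average}, outside a set of words of proportion at most $Ce^{CR}\theta^n$, all of these centers satisfy $\dist(\sigma_vx,\sigma_vy)\le1$. If $s$ is small, both exceptional proportions are exponentially small in $n$.

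For every other word $v$,
\[ \sigma_v(B(x,R))\subset B(x,R/4+3)\subset B(x,R).\]
By Lemma \ref{lem:strict} and compactness, $\|D\sigma_v\|$ is bounded on this ball by a constant less than $1$. Apply the iterates of $\sigma_v$ to the geodesic from $x$ to $\sigma_vx$. The images stay in the ball, and their lengths decrease geometrically. So the orbit of $x$ converges to a fixed point of $\sigma_v$, and $f_v$ is equivalent to a rational map. \qed

\section{The contraction coefficient}

In this section $f$ is any Thurston map with hyperbolic orbifold. Write $\phi=\phi_f$, $\rho=\rho(\phi)$ and $r=r(\LLL_f)$. For $g\in\dom(\phi^n)$ we have $\sigma^n(g\tau)=\phi^n(g)\,\sigma^n(\tau)$.
\gap

\noindent{\bf Proof of Theorem \ref{thm:rho}.} It suffices to prove three statements: $\rho\ge r$; $\rho\le\max(1,r)$; and $\rho<1$ if $r<1$.
\gap

\noindent{\bf 1.} Let $w$ be an integer combination of the curves of a multicurve, and let $M_w$ be the corresponding multitwist. The winding numbers of the cross-ratios form a finite set of homomorphisms $G\to\Z$. Those of the coordinates $t_i$ in the proof of Lemma \ref{lem:geom} recover the coefficients of $w$, up to sign. Hence $\|w\|_1\le C|M_w|$.

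Dehn twists form finitely many conjugacy classes, so $|T_\gamma^j|\le Cj+C_\gamma$. For sufficiently divisible $j$, the element $T_\gamma^j$ lies in $\dom(\phi^n)$, and by \cite[Theorem 1.2]{Pil}
\[\phi^n(T_\gamma^j)=M_{j\LLL_f^n\gamma}.\]
Let $j\to\infty$, and then take the supremum over $\gamma$. We find that the inner upper limit in the definition of $\rho$ is at least $\|\LLL_f^n\|/C$. Therefore $\rho\ge r$.
\gap

\noindent{\bf 2.} Let $s>r$ with $s\ne1$. By Lemma \ref{lem:depth}, there is $N$ such that $V\circ\sigma^N\le s^NV+C_N$. Iterating gives
\begin{equation}\label{eq:growth}
V\circ\sigma^n\le C_s\max(1,s)^n\,V\qquad\text{for all }n .
\end{equation}

Fix $x\in\TTT$, and fix paths from $x$ to its images under the generators of $G$. Given $g\in\dom(\phi^n)$, concatenating translates of these paths gives a path $\alpha$ from $x$ to $gx$. Its length is at most $C|g|$, and $V\le C$ along it. The path $\sigma^n(\alpha)$ joins $\sigma^n(x)$ to $\phi^n(g)\sigma^n(x)$. By Lemma \ref{lem:geom}(4) and (\ref{eq:growth}),
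\begin{equation}\label{eq:word}
|\phi^n(g)|\le C_s\max(1,s)^n\operatorname{length}(\sigma^n(\alpha))+C_n .
\end{equation}
Since $\sigma$ does not increase length, $\rho\le\max(1,s)$. Letting $s$ decrease to $r$ gives $\rho\le\max(1,r)$.
\gap

\noindent{\bf 3.} Suppose $r<1$, and take $r<s<1$. By (\ref{eq:growth}), all the paths $\sigma^n(\alpha)$ lie in one set $\{V\le C'\}$, independent of $g$ and $n$. This set is compact modulo the finite-index subgroup $\dom(\phi^{N_0})$, and the function $\|D\sigma^{N_0}\|$ is invariant under that subgroup. By Lemma \ref{lem:strict}, the function is at most some $\theta<1$ on this set. Hence
\[\operatorname{length}(\sigma^n(\alpha))\le C\theta^{\lfloor n/N_0\rfloor}|g|,\]
and (\ref{eq:word}) gives $\rho\le\theta^{1/N_0}<1$. \qed

\end{document}
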